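\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\unit}{\mathbf{e}}

\begin{document}

\title{\bfseries Pyramids of arrows and\\ finitely dependent colorings of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how many colors are needed to color a regular tree at
random, symmetrically and with a finite range of dependence.

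We read local events on a tree as the pieces of a heap, and finite
dependence as a weak form of the multiplicative property of Bernoulli
measures on trace monoids. We then give a procedure that halves the
distance above which pieces can be freely assembled, while preserving
the ability to complete a heap into a pyramid at any vertex.

It follows that an automorphism-invariant, finitely dependent proper
coloring of the $d$-regular tree uses at least $d+1$ colors, and at
least $2d-1$ colors if edges are colored. Both bounds are optimal. In
particular, three colors never suffice for $d\geq3$. The same procedure
shows that every strongly irreducible subshift over a finitely generated
free group carries an invariant probability measure. This answers, for
these groups, a question of Frisch, Seward and Zucker.
\end{abstract}

\section{Introduction}

A random labeling of a graph is \emph{finitely dependent} if, for some
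integer~$k$, its restrictions to any two sets at distance greater than
$k$ are independent. Holroyd and Liggett~\cite{HL} discovered that a
stationary proper coloring of $\Z$ can have this property, although no
finite-range function of independent variables produces such a
coloring. Their discovery raises a basic problem. Given a graph with
many symmetries, how many colors does an invariant and finitely
dependent proper coloring require? The answer is $3$ on~$\Z$, and it is
$4$ on $\Z^n$ for $n\geq2$~\cite{HL,HSW,Hol}.

We consider the $d$-regular tree~$T_d$. Holroyd~\cite{Hol} asked whether
the cubic tree has any finitely dependent coloring invariant under all
its automorphisms. Tim\'ar~\cite{Tim} and Akbari \emph{et
al.}~\cite{Akb} constructed such colorings for every~$d$, and a standard
reduction brings the number of colors down to $d+1$. On the side of
lower bounds, even the existence of a coloring with three colors has
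remained undecided. The best result we know of~\cite{Range} states that
its range of dependence would be at least $4$ if $d\geq3$, and at least
$8$ if $d\geq6$.

A second problem comes from symbolic dynamics. A subshift is
\emph{strongly irreducible} if any two of its patterns, placed far enough
from each other, occur in a common configuration. The support of a
finitely dependent process is an example. Frisch, Seward and
Zucker~\cite{FSZ} asked whether a strongly irreducible subshift can fail
to have an invariant probability measure, over the free group of rank
two, which is the case they needed, or over any non-amenable group.

Our approach has an analogue in the work of Abbes~\cite{Abb} on the random
generation of heaps of pieces. The target there is a Bernoulli
measure~\cite{AM}. Its probabilities are multiplicative, so that any heap
may follow any other one. The output of a distributed generator cannot
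in general be concatenated with itself without destroying this property.
The remedy of~\cite{Abb} is to set one letter aside, to let independent
sources produce the remaining pieces, and to drop the missing letter on
top of them. Only the resulting \emph{pyramids} are retained, and these
can be piled up indefinitely.

Two similar moves appear in our impossibility proof. A finitely dependent
process is multiplicative on patterns which are far apart. We retain only
those patterns that may follow any other pattern at half this distance.
To see that enough of them remain, we set one vertex aside, we let its
branches behave independently, and we drop a piece at this vertex to form
a pyramid. After finitely many halvings, the remaining pieces can be
assembled without any restriction of distance. Unlike in~\cite{Abb}, only
the positivity of probabilities matters to us, and the M\"obius
polynomial plays no role.

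We obtain the following results. The least number of colors on $T_d$ is
exactly $d+1$ for vertices and exactly $2d-1$ for edges
(Theorem~\ref{thm:tree}). Both values come from a general statement on
free products of groups (Theorem~\ref{thm:free}). Every strongly
irreducible subshift over a finitely generated virtually free group has
an invariant probability measure (Theorem~\ref{thm:measure}); we are not
aware of an earlier proof for any non-amenable group. Finally, no quantum
distributed algorithm colors trees of maximal degree $d$ with $d$ colors
in a constant number of rounds (Corollary~\ref{cor:quantum}).

Which parts of the argument have appeared before? The numbers $d+1$ and
$2d-1$ are those found by Marks~\cite{Marks} for Borel colorings.
Theorem~\ref{thm:free} is modeled on his main theorem, and we borrow from
him the assignment of colors to free factors, which also underlies the
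distributed lower bound of~\cite{Bra}. His games are played on the input
of a deterministic rule, and a finitely dependent process comes with no
such input. Nor can one use inequalities valid for all factors of
independent variables, since such factors do color $T_d$ with $d$ colors
for $d\geq3$~\cite{CMT}. The non-signaling bound of~\cite{Coi} for
coloring trees concerns degrees which are large compared with the number
of colors.

The closest technique is that of Brandt and G\"ottlicher~\cite{BG}. They
prove a lower bound of $2^{\Omega(\log^*n)}$ for sinkless orientation in
the online-LOCAL model, using instances built by repeated reflections.
The idea of gaining distance by placing copies of a pattern in the
branches of a vertex should be credited to them. To our knowledge, their
bound does not cover colorings. Indeed, the reduction from coloring to
orientation requires colored edges, and then the branches of a vertex are
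no longer alike. Our Halving Procedure treats unrelated branches and
assumes no symmetry. In exchange, it gives no quantitative bound.

\medskip
\emph{Outline.}\quad Section~\ref{sec:illus} illustrates the method on
the cubic tree. Section~\ref{sec:prelim} gathers preliminaries on heaps
and on finite dependence. The Halving Procedure is described and analyzed
in Section~\ref{sec:halving}. It is applied to colorings in
Section~\ref{sec:colorings} and to invariant measures in
Section~\ref{sec:measures}. Section~\ref{sec:persp} discusses distributed
computation and some remaining questions.

\section{Illustrating the method on the cubic tree}
\label{sec:illus}

This section is informal, and the proofs do not depend on it. Assume that
we are given an invariant random proper coloring of $T_3$ with colors
$1,2,3$. Label the edges once and for all with $1,2,3$, so that every
vertex sees the three labels. A vertex of color $i$ draws an \emph{arrow}
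along its edge with label~$i$. Every vertex thus draws one arrow, and no
edge carries two opposite arrows.

\subsection{Illustrating the obstruction for range 1}

Let $w$ be a vertex, and let $u_i$ be its neighbor across the edge with
label~$i$. If the coloring is $1$-dependent, the colors of $u_1,u_2,u_3$
are independent. With positive probability, $u_i$ has color $i$ for every
color $i$ in use. On this event no arrow is available to~$w$, a
contradiction.

\subsection{Illustrating the obstruction for range 3}

If the coloring is only $3$-dependent, the neighbors of $w$ may
cooperate. We therefore sort the arrows into two classes. Call an arrow
drawn by $w$ \emph{good} if it is compatible with every event of positive
probability that depends only on vertices lying ahead of it, at distance
at least $2$ from~$w$. By invariance, the reverse of a good arrow is
good.

For each arrow at $w$ which is not good, choose an event that excludes
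it. These events lie in different branches of~$w$, hence at mutual
distance at least~$4$. They are independent, and they occur together with
positive probability. Next, for each good arrow at~$w$, require the
reverse arrow. These requirements can be added one after the other, since
they are good and at mutual distance~$2$. Once more, no arrow is left
for~$w$.

For a larger range, one application of this idea does not reach the
neighbors of~$w$. We shall define good \emph{sets} of arrows, in such a
way that the definition can be applied again to its own output.

\section{Preliminaries on heaps and on finite dependence}
\label{sec:prelim}

\subsection{The trace monoid of a tree}

\subsubsection*{Arrows}

Let $T$ be a countable tree, not necessarily locally finite, with graph
distance~$\delta$. We fix a set $W$ of vertices, called \emph{sites},
each of finite and positive degree. An \emph{arrow} is a pair $a=(w,v)$
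where $w$ is a site and $v$ is a neighbor of~$w$. The vertex $w$ is the
\emph{tail} of $a$ and $v$ is its \emph{head}. Let $\Sigma$ be the set of
arrows, and let $\Sigma_w$ be the finite set of arrows with tail~$w$.

Deleting the edge $\{w,v\}$ cuts $T$ into two components. The
\emph{back} $H^-(a)$ is the one containing~$w$, and the \emph{front}
$H^+(a)$ is the one containing~$v$. Two arrows \emph{commute} if their
backs are disjoint, that is, if the back of each one lies in the front of
the other. Pictorially, they point at each other.

\subsubsection*{Heaps, cliques and pyramids}

Words over $\Sigma$, up to exchanges of adjacent commuting letters, form a
trace monoid. In the terms of~\cite{Abb}, the resources used by an arrow
are the vertices of its back. A trace is pictured as a heap~\cite{Vie}:
pieces are dropped one at a time, and each one comes to rest above the
earlier pieces with which it does not commute. A heap is a \emph{pyramid}
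if it has a single maximal piece.

A \emph{clique} is a finite set of pairwise commuting arrows, or
equivalently a heap with one layer. The empty clique is denoted
by~$\unit$, and an arrow $a$ is identified with the clique~$\{a\}$. For
two cliques $x$ and~$y$, we write $x\parallel y$ if every arrow of $x$
commutes with every arrow of~$y$. In this case the product $x\cdot y$ is
the clique $x\cup y$. We let $\delta(x,y)$ be the least distance between a
tail of $x$ and a tail of~$y$, and we define $\delta(x,w)$ likewise for a
vertex~$w$. These quantities are infinite if one of the cliques is empty.

\begin{lemma}
\label{lem:branches}
\begin{enumerate}
\item Commuting arrows have distinct tails. Distinct arrows with a common
head commute.
\item Let $a\neq b$ be two arrows with tail~$w$, and let $x,y$ be cliques
such that $x\parallel a$ and $y\parallel b$. Then $x\parallel y$ and
\[
\delta(x,y)=\delta(x,w)+\delta(y,w).
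\]
Furthermore, no arrow of $y$ commutes with~$a$.
\end{enumerate}
\end{lemma}

\begin{proof}
The tail of an arrow belongs to its back. The backs of the arrows with
head $v$ are distinct components of $T\setminus\{v\}$. This proves
point~1.

For point~2, the backs of the arrows of $x$ lie in $H^+(a)$, and those of
the arrows of $y$ lie in~$H^+(b)$. These two sets are distinct components
of $T\setminus\{w\}$. They are thus disjoint, and any path from one to the
other visits~$w$. The last claim follows from $H^+(b)\subseteq H^-(a)$.
\end{proof}

Let us say that a family of cliques $(x_a)_{a\in\Sigma_w}$
\emph{surrounds} the site $w$ if $x_a\parallel a$ for all $a\in\Sigma_w$.
Some of the $x_a$ may be empty. By Lemma~\ref{lem:branches}, the product
$x=\prod_a x_a$ is a clique. If an arrow $a\in\Sigma_w$ is dropped
on~$x$, it forms a pyramid with all the pieces of the $x_b$ for
$b\neq a$, and it leaves the pieces of $x_a$ uncovered. Hence the clique
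of maximal pieces of the heap $x\cdot a$ is $x_a\cdot a$.

\subsection{Finite dependence and irreducibility}

Let $W$ be a countable metric space and let $(A_w)_{w\in W}$ be finite
sets. A nonempty set $\X\subseteq\prod_w A_w$ is
\emph{$k$-irreducible} if the following holds: for all finite sets
$F,F'\subseteq W$ at distance greater than~$k$, and for all
$\xi,\xi'\in\X$, some element of $\X$ agrees with $\xi$ on $F$ and with
$\xi'$ on~$F'$. It is \emph{strongly irreducible} if it is
$k$-irreducible for some~$k$.

\begin{lemma}
\label{lem:support}
\begin{enumerate}
\item The support of a $k$-dependent process with values in $\prod_wA_w$
is $k$-irreducible.
\item Assume that the balls of $W$ are finite. Let $\X$ be
$k$-irreducible, and let $\Phi$ be a map on $\X$ such that $\Phi(\xi)(w)$
depends only on the restriction of $\xi$ to the ball of radius $\rho$
around~$w$. Then $\Phi(\X)$ is $(k+2\rho)$-irreducible.
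\end{enumerate}
\end{lemma}

\begin{proof}
A cylinder meets the support if and only if it has positive probability.
For cylinders based on $F$ and on~$F'$, the probability of the
intersection is the product of the probabilities, whence point~1. For
point~2, apply the definition to the $\rho$-neighborhoods of $F$
and~$F'$.
\end{proof}

The support inherits the symmetries of the law. If the process is almost
surely a proper coloring, then every point of its support is a proper
coloring.

A finitely generated group $\Gamma$ will carry the word metric $|g^{-1}h|$
of a finite symmetric generating set. For a finite set~$A$, it acts on
$A^\Gamma$ by $(g\xi)(h)=\xi(g^{-1}h)$. A \emph{subshift} is a nonempty,
closed and invariant subset of~$A^\Gamma$. Strong irreducibility does not
depend on the generating set.

\section{The Halving Procedure}
\label{sec:halving}

Throughout this section, the tree $T$ and its set of sites $W$ are fixed.

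\subsection{Description of the procedure}

\begin{definition}
Let $r\geq0$ be a real number. A set $\A$ of cliques is
\emph{$r$-admissible} if it contains $\unit$ and has the two following
properties.
\begin{description}
\item[Multiplicativity at range $r$.] If $x,y\in\A$ satisfy
$x\parallel y$ and $\delta(x,y)>r$, then $x\cdot y\in\A$.
\item[Pyramid property.] If $(x_a)_{a\in\Sigma_w}$ surrounds a site $w$
and if $\prod_ax_a\in\A$, then $x_a\cdot a\in\A$ for at least one
$a\in\Sigma_w$.
\end{description}
\end{definition}

We do not require $\A$ to be closed under taking subsets.

A \emph{selection} is an element $\xi$ of $\prod_{w\in W}\Sigma_w$, hence
the choice of one arrow at each site. A clique \emph{occurs} in $\xi$ if
all its arrows are chosen by~$\xi$. For a set $\X$ of selections, let
$\A(\X)$ be the set of cliques which occur in some element of~$\X$.

\begin{lemma}
\label{lem:start}
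If a set $\X$ of selections is $k$-irreducible for the
distance~$\delta$, then $\A(\X)$ is $k$-admissible.
\end{lemma}

\begin{proof}
We have $\unit\in\A(\X)$ since $\X$ is nonempty. Multiplicativity is the
irreducibility of~$\X$, applied to the tails of $x$ and of~$y$. If
$\prod_ax_a$ occurs in $\xi\in\X$, then $x_a\cdot a$ occurs in $\xi$ for
the arrow $a=\xi(w)$. This is the pyramid property.
\end{proof}

Given an $r$-admissible set~$\A$, one step of the procedure outputs the
set of cliques that may follow any member of $\A$ at half the range:
\begin{equation}
\label{eq:half}
\A'=\bigl\{\,y\ :\ x\cdot y\in\A\text{ for all $x\in\A$ such that
$x\parallel y$ and $\delta(x,y)>r/2$}\,\bigr\}.
\end{equation}

\subsection{Analysis of the procedure}

\subsubsection*{One step}

\begin{proposition}
\label{prop:half}
If $\A$ is $r$-admissible, then $\A'\subseteq\A$ and $\A'$ is
$(r/2)$-admissible.
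\end{proposition}

\begin{proof}
Taking $x=\unit$ in~\eqref{eq:half} shows that $\A'\subseteq\A$. It is
also clear that $\unit\in\A'$.

\medskip
\emph{Proof of multiplicativity.}\quad Let $y,z\in\A'$ be such that
$y\parallel z$ and $\delta(y,z)>r/2$. Consider any $x\in\A$ with
$x\parallel y\cdot z$ and $\delta(x,y\cdot z)>r/2$. Since $y\in\A'$, we
have $x\cdot y\in\A$. Moreover $x\cdot y\parallel z$ and
$\delta(x\cdot y,z)>r/2$. Since $z\in\A'$, we obtain
$x\cdot y\cdot z\in\A$. Hence $y\cdot z\in\A'$.

\medskip
\emph{Proof of the pyramid property.}\quad Let $(y_a)_{a\in\Sigma_w}$
surround a site~$w$, with $y=\prod_ay_a\in\A'$. Assume, for a
contradiction, that $y_a\cdot a\notin\A'$ for all $a\in\Sigma_w$.
By~\eqref{eq:half}, for each $a\in\Sigma_w$ there is a clique $x_a\in\A$
such that:
\begin{align}
\label{eq:witness}
x_a&\parallel y_a\cdot a,&
\delta(x_a,y_a\cdot a)&>r/2,&
x_a\cdot y_a\cdot a&\notin\A.
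\end{align}
In particular $x_a\parallel a$ and $\delta(x_a,w)>r/2$. For $a\neq b$
in~$\Sigma_w$, Lemma~\ref{lem:branches} then gives:
\begin{gather}
\label{eq:far}
x_a\parallel x_b\quad\text{and}\quad\delta(x_a,x_b)>r,\\
\label{eq:cross}
x_a\parallel y_b\quad\text{and}\quad\delta(x_a,y_b)>r/2.
\end{gather}

The set $\Sigma_w$ is finite. By~\eqref{eq:far} and by the
multiplicativity of $\A$ at range~$r$, applied repeatedly, the clique
$x=\prod_ax_a$ belongs to~$\A$. By~\eqref{eq:witness}
and~\eqref{eq:cross}, we have $x\parallel y$ and $\delta(x,y)>r/2$. Since
$y\in\A'$, it follows that:
\[
\prod_{a\in\Sigma_w}(x_a\cdot y_a)=x\cdot y\in\A.
\]
The family $(x_a\cdot y_a)_{a\in\Sigma_w}$ surrounds~$w$. The pyramid
property of $\A$ thus provides an arrow $a\in\Sigma_w$ such that
$x_a\cdot y_a\cdot a\in\A$, which contradicts~\eqref{eq:witness}.
\end{proof}

\subsubsection*{Iteration}

Under a Bernoulli measure, the probability that a heap begins with a
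given clique is the product of the weights of its letters. In particular,
it is positive for every clique. The next result finds a sub-alphabet on
which the same positivity holds, and which is large enough to reach every
site.

\begin{theorem}
\label{thm:core}
Let $\X$ be a strongly irreducible set of selections. There exists a set
of arrows $\Sigma_0\subseteq\Sigma$ such that:
\begin{enumerate}
\item Every site is the tail of an arrow of\/~$\Sigma_0$.
\item Every clique made of arrows of\/ $\Sigma_0$ occurs in some element
of~$\X$.
\item Every automorphism of $T$ which preserves $W$ and $\X$
preserves~$\Sigma_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\X$ be $k$-irreducible. Put $\A_0=\A(\X)$, and let $\A_{j+1}$ be
obtained from $\A_j$ by~\eqref{eq:half} with $r=k/2^j$. By
Lemma~\ref{lem:start} and Proposition~\ref{prop:half}, the set $\A_j$ is
$(k/2^j)$-admissible and contained in~$\A_0$. Choose $J$ with $2^J>k$, and
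put:
\[
\Sigma_0=\{a\in\Sigma\ :\ a\in\A_J\}.
\]

Point~1 is the pyramid property of~$\A_J$, applied to the family with
$x_a=\unit$ for all~$a$. Commuting arrows have distinct tails, so their
distance is at least $1>k/2^J$. By multiplicativity and by induction on
its size, any clique made of arrows of $\Sigma_0$ belongs to~$\A_J$,
hence to~$\A_0$. This is point~2. Finally, an automorphism as in point~3
preserves~$\A_0$, the relation $\parallel$ and the distance~$\delta$.
By~\eqref{eq:half} it preserves every~$\A_j$, and thus~$\Sigma_0$.
\end{proof}

\section{Colorings of free products}
\label{sec:colorings}

\subsection{A general result}

Let $\Gamma_1,\dots,\Gamma_n$ be nontrivial groups, with finite symmetric
generating sets $S_i\subseteq\Gamma_i\setminus\{1\}$. We equip the free
product $\Gamma=\Gamma_1*\dots*\Gamma_n$ with the generating set
$S=S_1\cup\dots\cup S_n$.

\begin{theorem}
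\label{thm:free}
Let $\X\subseteq\{1,\dots,n\}^\Gamma$ be invariant and strongly
irreducible. There exists an index $i$ with the following property: for
every finite set $F\subseteq\Gamma_i$, some element of $\X$ is identically
equal to $i$ on~$F$.
\end{theorem}

\begin{proof}
Consider the graph $T$ whose vertices are the elements $g\in\Gamma$ and
the cosets $g\Gamma_i$ for $1\leq i\leq n$, with an edge between $g$ and
each~$g\Gamma_i$. By the normal form theorem for free products, $T$~is a
tree~\cite{Ser}. The group $\Gamma$ acts on it by left multiplication. We
take $W=\Gamma$ as the set of sites; each of them has degree~$n$.

We identify $\xi\in\{1,\dots,n\}^\Gamma$ with the selection that chooses
the arrow $(g,g\Gamma_{\xi(g)})$ at each site~$g$. This identification
commutes with the actions of~$\Gamma$. For $s\in S_i$, the sites $g$ and
$gs$ are both adjacent to~$g\Gamma_i$. Therefore
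$\delta(g,h)\leq2|g^{-1}h|$ for all $g,h\in\Gamma$. If $\X$ is
$k$-irreducible for the word metric, it is thus $2k$-irreducible
for~$\delta$.

Let $\Sigma_0$ be given by Theorem~\ref{thm:core}. By point~1, it
contains an arrow $(1,\Gamma_i)$ for some~$i$. By point~3, it contains
$(g,\Gamma_i)$ for all $g\in\Gamma_i$. These arrows have a common head, so
any finite number of them form a clique by Lemma~\ref{lem:branches}.
Point~2 completes the proof.
\end{proof}

Let $\chi_i$ be the chromatic number of the Cayley graph of
$(\Gamma_i,S_i)$.

\begin{corollary}
\label{cor:chromatic}
Let $\X$ be an invariant and strongly irreducible set of proper colorings
of the Cayley graph of $(\Gamma,S)$, with $q$ colors. Then:
\[
q\geq1+\sum_{i=1}^n(\chi_i-1).
\]
The same bound holds for every $\Gamma$-invariant and finitely dependent
random proper coloring of this graph.
\end{corollary}

\begin{proof}
Assume that $q\leq\sum_i(\chi_i-1)$. Split the colors into disjoint
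classes $C_1,\dots,C_n$ with $|C_i|\leq\chi_i-1$, and replace each color
by the index of its class. The image of $\X$ is invariant, and it is
strongly irreducible by Lemma~\ref{lem:support}. Let $i$ be the index
given by Theorem~\ref{thm:free} for this image. By the de~Bruijn--Erd\H os
theorem, some finite set $F\subseteq\Gamma_i$ induces a subgraph with
chromatic number~$\chi_i$. But some element of $\X$ colors $F$ properly
with the colors of~$C_i$, a contradiction. For a random coloring, apply
the bound to its support.
\end{proof}

\subsection{Example: the regular tree}

We use the following theorem of Tim\'ar~\cite[Th.~1]{Tim}: every graph of
maximal degree $D$ has a $4$-dependent proper coloring with at most
$4^{D(D+1)/2}$ colors, which is a factor of independent and identically
distributed variables. The law of such a coloring is invariant under all
automorphisms.

\begin{theorem}
\label{thm:tree}
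Let $d\geq2$. Consider random colorings of $T_d$ which are finitely
dependent and invariant in law under all automorphisms.
\begin{enumerate}
\item There is such a proper coloring of the vertices with $q$ colors if
and only if $q\geq d+1$.
\item There is such a proper coloring of the edges with $q$ colors if and
only if $q\geq2d-1$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Proof of necessity.}\quad The tree $T_d$ is the Cayley graph of the
free product of $d$ copies of $\Z/2\Z$, and this group acts on it by
automorphisms. Here $\chi_i=2$, and Corollary~\ref{cor:chromatic} gives
$q\geq d+1$.

For edges, take $\Gamma=\Gamma_1*\Gamma_2$ with two copies of $\Z/d\Z$ and
with $S_i=\Gamma_i\setminus\{1\}$. The graph whose vertices are the cosets
of $\Gamma_1$ and of~$\Gamma_2$, with one edge $\{g\Gamma_1,g\Gamma_2\}$
for each $g\in\Gamma$, is a $d$-regular tree on which $\Gamma$ acts. Its
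line graph is the Cayley graph of $(\Gamma,S)$. Since $\chi_1=\chi_2=d$,
we obtain $q\geq2d-1$.

\medskip
\emph{Proof of sufficiency.}\quad This part is known. Start from
Tim\'ar's coloring of a graph of maximal degree~$D$. As long as the
largest color exceeds $D+1$, let all the vertices of this color switch to
the least color absent from their neighbors. These vertices are pairwise
non-adjacent, so the coloring remains proper. Each step preserves
invariance and increases the range by at most~$2$. We end with $D+1$
colors. Apply this to~$T_d$, where $D=d$, and to its line graph, where
$D=2d-2$.
\end{proof}

\begin{remark}
The lower bound of point~1 uses only the automorphisms that preserve a
fixed proper labeling of the edges with $d$ labels. Some symmetry is of
course needed, since a deterministic coloring with two colors is
$0$-dependent.
\end{remark}

\subsection{Other examples}

Let $\Gamma_1,\dots,\Gamma_n$ be finite, with
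$S_i=\Gamma_i\setminus\{1\}$. The Cayley graph of $\Gamma$ is a tree of
complete graphs, of degree $D=\sum_i(|\Gamma_i|-1)$. The two arguments
above show that the least number of colors is exactly $D+1$.

Theorem~\ref{thm:free} also constrains improper colorings. Write
$d=d_1+\dots+d_q$ with positive integers~$d_i$, and let $\Gamma_i$ be the
free product of $d_i$ copies of $\Z/2\Z$. Consider any invariant and
finitely dependent labeling of $T_d$ by $\{1,\dots,q\}$. Then, for
some~$i$, arbitrarily large balls of a $d_i$-regular subtree are entirely
labeled $i$ with positive probability. In particular, if $q\leq d/2$, the
monochromatic components cannot have bounded size.

\section{Invariant measures on strongly irreducible subshifts}
\label{sec:measures}

A subshift with no invariant measure supports a flow on the Cayley graph
with a positive output at every vertex. Following this flow yields a
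selection with no opposite arrows, which Theorem~\ref{thm:free} forbids.

\begin{theorem}
\label{thm:measure}
Let $\Gamma$ be a finitely generated group having a free subgroup of
finite index. Every strongly irreducible subshift over $\Gamma$ carries a
$\Gamma$-invariant Borel probability measure.
\end{theorem}

\begin{proof}
Let $\X\subseteq A^\Gamma$ be a strongly irreducible subshift. We treat
three cases of increasing generality.

\medskip
\emph{Free products of groups of order two.}\quad Assume that $\Gamma$ is
the free product of the groups $\{1,s_i\}$ for $1\leq i\leq d$. In the
space $C(\X)$ of real continuous functions, consider the linear subspace:
\[
L=\Bigl\{\ \xi\mapsto\sum_{i=1}^d\bigl(f_i(\xi)-f_i(s_i\xi)\bigr)\ :\
f_1,\dots,f_d\in C(\X)\Bigr\}.
\]
We claim that $L$ contains no everywhere positive function. Assume that
$f_1,\dots,f_d$ yield such a function. Since $\X$ is compact, the
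positivity persists under small uniform perturbations of the~$f_i$. We
may thus assume that each $f_i$ depends on finitely many coordinates. For
$\xi\in\X$ and $g\in\Gamma$, define:
\[
\Phi(\xi)(g)=\min\bigl\{\,i\ :\ f_i(g^{-1}\xi)>f_i(s_ig^{-1}\xi)\,\bigr\}.
\]
The set on the right is nonempty by the assumed positivity. The map
$\Phi$ commutes with the action of~$\Gamma$, and $\Phi(\xi)(g)$ depends
only on the restriction of $\xi$ to a ball of fixed radius around~$g$.
Hence $\Phi(\X)$ is invariant, and it is strongly irreducible by
Lemma~\ref{lem:support}. Theorem~\ref{thm:free} provides an index $i$ and
a point $\xi\in\X$ such that $\Phi(\xi)(1)=\Phi(\xi)(s_i)=i$. As
$s_i^{-1}=s_i$, these two equalities imply:
\[
f_i(\xi)>f_i(s_i\xi)\qquad\text{and}\qquad f_i(s_i\xi)>f_i(\xi).
\]
This contradiction proves the claim.

By the Hahn--Banach theorem, $L$ can be separated from the open convex
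cone of everywhere positive functions. We obtain a nonzero continuous
linear form which vanishes on $L$ and is nonnegative on this cone. By the
Riesz theorem, it is a multiple of a probability measure on~$\X$. Since it
vanishes on~$L$, this measure is invariant under each~$s_i$, hence
under~$\Gamma$.

\medskip
\emph{Free groups.}\quad Assume that $\Gamma$ is free of rank~$m$. It is
the subgroup of words of even length in the free product $\Lambda$ of
$m+1$ groups of order two. Let $\Y$ be the set of those
$\eta\in A^\Lambda$ such that, for all $g\in\Lambda$, the configuration
$(\eta(gh))_{h\in\Gamma}$ belongs to~$\X$. Since $\X$ is invariant, this
condition depends only on the coset~$g\Gamma$. Thus $\Y$ is a subshift
over~$\Lambda$, and it is the product of two copies of~$\X$, one on each
coset.

Let $\X$ be $k$-irreducible, and let $K$ bound the length in $\Lambda$ of
the elements of length at most $k$ in~$\Gamma$. Two sets at distance
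greater than $K$ in $\Lambda$ meet each coset in sets at distance greater
than $k$ for the metric of~$\Gamma$. Gluing separately on each coset
shows that $\Y$ is $K$-irreducible. By the first case, $\Y$~carries a
$\Lambda$-invariant probability measure. Its image under restriction to
$\Gamma$ is a $\Gamma$-invariant probability measure on~$\X$.

\medskip
\emph{General case.}\quad Let $\Gamma_0$ be a free subgroup of finite
index in~$\Gamma$. It is finitely generated. Let $R$ be a set of
representatives of the cosets~$\Gamma_0g$. The formula
\[
\Psi(\xi)(h)=\bigl(\xi(hr)\bigr)_{r\in R},\qquad h\in\Gamma_0,
\]
defines a $\Gamma_0$-equivariant homeomorphism from $\X$ onto a subshift
of~$(A^R)^{\Gamma_0}$. If $hr$ and $h'r'$ are at distance at most $k$
in~$\Gamma$, then $h^{-1}h'$ belongs to a finite set which depends only on
$k$ and~$R$. Hence $\Psi(\X)$ is strongly irreducible. By the second
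case, $\X$~carries a $\Gamma_0$-invariant probability measure~$\mu$. The
average of the measures~$g\mu$, for $g$ ranging over representatives of
the cosets~$g\Gamma_0$, is $\Gamma$-invariant.
\end{proof}

\section{Computational issues and perspectives}
\label{sec:persp}

Finite dependence is a constraint that every distributed algorithm
obeys, even a quantum one. In the quantum-LOCAL model, the vertices of a
graph know its size~$n$, hold distinct identifiers and number their
incident edges. They share no initial randomness or entanglement, and they
exchange quantum messages in synchronous rounds. We use two standard
facts about an algorithm with $t$ rounds~\cite{Akb}. First, for fixed
inputs, the outputs on two sets at distance greater than $2t$ are
independent. Second, for fixed~$n$, the law of the outputs on a set
depends only on the neighborhood of radius $t$ of this set, inputs
included.

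Flin, Li and Suomela~\cite{FLS} have shown that graphs of maximal degree
$d$ can be colored in this model with $d+1$ colors, with high probability,
in a number of rounds independent of~$n$. Not even one color can be saved
on trees.

\begin{corollary}
\label{cor:quantum}
Fix $d\geq2$ and $t\geq0$. No quantum-LOCAL algorithm with $t$ rounds
properly colors all $n$-vertex trees of maximal degree at most~$d$, using
$d$ colors, with a failure probability tending to $0$ as $n\to\infty$.
\end{corollary}

\begin{proof}
Fix an edge $\{u,v\}$ of~$T_d$, and put $k=2t+2$. The invariant and
$k$-dependent laws on $\{1,\dots,d\}^{T_d}$ form a weakly compact set,
since both conditions are identities between probabilities of cylinders.
On this set, the function $\pr(X_u=X_v)$ is continuous. It does not
vanish, by Theorem~\ref{thm:tree} and because automorphisms act
transitively on edges. It is therefore bounded below by some
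$\varepsilon>0$.

Assume that an algorithm as in the statement exists. Run its local
operations, with parameter~$n$, on the infinite tree~$T_d$. Give the
vertices independent uniform identifiers and independent uniform
numberings of their edges. If identifiers collide, extend the local
operations arbitrarily, with outputs in $\{1,\dots,d\}$. The output $X$ is
invariant and $k$-dependent, so that $\pr(X_u=X_v)\geq\varepsilon$.

With probability tending to~$1$, the vertices within distance $t+1$ of
$\{u,v\}$ have distinct identifiers. For large~$n$, they then form part of
a legal instance with $n$ vertices, in which the outputs at $u$ and $v$
have the same joint law. Hence $\pr(X_u=X_v)$ tends to~$0$, a
contradiction.
\end{proof}

This argument gives no rate of growth for the number of rounds. The
reason is that the cliques chosen in~\eqref{eq:witness} may have very
different probabilities from one branch to another. It would be
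interesting to control them, and to reach for colorings the bound that
Brandt and G\"ottlicher obtain for sinkless orientation.

Two further questions are left open. Consider first colorings of $T_{2m}$
which are only required to be invariant under the free group of rank~$m$.
Corollary~\ref{cor:chromatic} shows that $m+1$ colors are necessary, and
$2m+1$ colors suffice. In the Borel setting the exact value is
$2m+1$~\cite{Marks}, but its proof uses a parity obstruction along
infinite lines, which finite cliques do not capture. Second,
Theorem~\ref{thm:measure} settles the question of~\cite{FSZ} for virtually
free groups only. Proposition~\ref{prop:half} relies on the fact that
distances add up across a vertex, and we do not know what should replace
this fact in an arbitrary non-amenable group.

\end{document}
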